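\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\scal}{\mathrm{Sc}}
\newcommand{\indaps}{\mathrm{Ind}_{\mathrm{APS}}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title{Scalar curvature on all smoothings of punctured four-manifolds}
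\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no smooth manifold homeomorphic to the punctured $K3$ surface has a complete metric of uniformly positive scalar curvature. The same holds for the complement of a tame graph in any closed topological spin four-manifold of non-zero signature. We also determine exactly which closed simply connected topological four-manifolds carry such a metric on some smoothing of their puncture. In these results the uniform bound may be replaced by non-negative scalar curvature together with $L^5$-integrability at infinity of the conformal Green's function.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Gromov \cite[\S 11.12]{Gro18} suggested that removing a point from a closed simply connected manifold should always make room for a complete metric of positive scalar curvature (psc). In dimension four this fails for \emph{uniformly} psc metrics. Chodosh, M\'aximo and Mukherjee \cite{CMM24} found a smooth structure on $K3\setminus\{p\}$ with no complete uniformly psc metric. Kumar and Zhang \cite[Theorem A]{KZ26} excluded the standard structure, and more generally the complement of a finite graph in a closed smooth spin four-manifold of non-zero signature. Chen \cite{Che26} obtained a parallel obstruction from Seiberg--Witten invariants.

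The last two results concern smooth structures that extend across the puncture. However, a punctured topological four-manifold is always smoothable \cite{FQ90}, and in uncountably many ways \cite{Gom93}. Only countably many of these come from closed smooth manifolds, and for Freedman's $E_8$ manifold none does. We prove that the signature obstruction applies to all of them, and we weaken the curvature hypothesis at the same time.

Throughout, $X$ is a closed connected oriented \emph{topological} four-manifold. A \emph{handlebody neighbourhood} is a neighbourhood homeomorphic to a finite disjoint union of manifolds $\natural^k(S^1\times D^3)$, $k\geq0$. We call a non-empty compact set $S\subset X$ \emph{thin} if it has arbitrarily small handlebody neighbourhoods. Finite sets, tame finite graphs and tame Cantor sets are thin. For a complete metric with $\scal\geq0$ on an open four-manifold, consider the condition
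\begin{equation}\label{eq:G}\tag{G}
\begin{gathered}
L=-6\Delta+\scal \text{ has a minimal positive Green's function } G,\\
\text{and } G(o,\cdot)\in L^5 \text{ outside a neighbourhood of the pole } o.
\end{gathered}
\end{equation}
Every uniformly psc metric satisfies \eqref{eq:G}.

\begin{theorema}\label{thm:A}
Let $X$ be spin with non-zero signature, and let $S\subset X$ be thin. Then no smoothing of $X\setminus S$ admits a complete uniformly psc metric. More generally, none admits a complete metric with $\scal\geq0$ satisfying \eqref{eq:G}.
\end{theorema}

For simply connected manifolds, spin or not, we obtain a classification.

\begin{theorema}\label{thm:B}
Let $X$ be simply connected, and let $S\subset X$ be finite and non-empty. The following are equivalent.
\begin{enumerate}
\item Some smoothing of $X\setminus S$ admits a complete uniformly psc metric.
\item Some smoothing of $X\setminus S$ admits a complete metric with $\scal\geq0$ satisfying \eqref{eq:G}.
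\item $X$ is homeomorphic to $\#^k(S^2\times S^2)$ or to $\#^a\CP^2\,\#^b\overline{\CP}{}^2$, for some $k,a,b\geq0$.
\end{enumerate}
\end{theorema}

Thus, up to homeomorphism, the only examples are punctures of closed psc manifolds. For instance, the Chern manifold $*\CP^2$ is excluded, although it is homotopy equivalent to $\CP^2$.

\begin{remark}
Thinness cannot be replaced by a condition on the homology of $S$. Multiply a Ricci-flat ALE metric on the interior of the $E_8$ plumbing by a strictly superharmonic function asymptotic to $r^{-2}$. The result is psc and asymptotic to a round cylinder. Take the connected sum of two copies with $\#^3(S^2\times S^2)$. By Freedman's theorems, this complete uniformly psc manifold is homeomorphic to the complement in $K3$ of two compact \emph{contractible} sets.
\end{remark}

Both theorems rest on a statement about the end alone, in which no four-dimensional metric appears. Note that a handlebody neighbourhood has exactly one spin$^c$ structure.

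\begin{theorema}\label{thm:C}
Let $S\subset X$ be thin. Suppose that a smoothing of $X\setminus S$ is exhausted by compact smooth domains whose boundaries admit psc metrics. Let $W$ be such a domain, with $X\setminus\inte W$ in the interior of a handlebody neighbourhood $U$ of $S$. Then the Heegaard Floer correction terms of the spherical summands of $\partial W$, for the spin$^c$ structure coming from $U$, add up to zero.
\end{theorema}

\subsection{Metrics without a uniform lower bound}
For a closed hypersurface $\Sigma$ with mean curvature $\mathrm H$, let $\mathcal L_\Sigma=-\Delta_\Sigma+\frac12(\scal_\Sigma-\mathrm H^2)$ be the modified stability operator of \cite{KZ26}. The next result supplies the exhaustion.

\begin{theorema}\label{thm:D}
Let $(M^4,g)$ be connected, open and complete, with $\scal\geq0$, and assume \eqref{eq:G}. Then every compact set lies in the interior of a compact smooth domain $W$ which has a psc metric, conformal to $g$, with $\lambda_1(\mathcal L_{\partial W})>0$.
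\end{theorema}

Condition \eqref{eq:G} puts no restriction on how fast the scalar curvature decays. It holds for ends bi-Lipschitz to a cone, and for metrics with $\mathrm{Ric}\geq0$ and volume growth of order greater than $5/2$; see Remark \ref{rem:examples}. In comparison, the reduction to the uniform case by Wang and Zhu \cite{WZ26} requires $\liminf r^2\scal>3/4$. The exponent $5$ in Theorem \ref{thm:D} is optimal, by Remark \ref{rem:sharp}.

We have not been able to remove \eqref{eq:G}. Gromov's original question, whether $K3\setminus\{p\}$ has any complete psc metric, is therefore not settled here. Theorem \ref{thm:A} shows that such a metric, on any smoothing, would have $G\notin L^5$ at infinity.

\subsection{Overview of the argument}
As in \cite{KZ26}, we cut the end along a $\mu$-bubble $\Sigma$, and we use their theorem that the APS index of the compact core vanishes. They then use the smooth filling of $\Sigma$ on the side of the puncture. In our setting this filling is only topological, and by itself it gives little control: the Poincar\'e sphere bounds a contractible topological manifold and has non-zero correction term.

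Instead we compare two cuts, separated by the boundary of a handlebody neighbourhood. The region between them is smooth. This forces the correction terms of $\Sigma$ to take a single value $d_0$ on the spin$^c$ structures that extend over the topological filling. If $\Sigma$ bounds smooth definite manifolds of both signs, then Elkies' theorem gives $d_0=0$. Up to orientation, only four spherical summands can prevent this. One is excluded by the linking form. Two more must cancel in pairs, by an estimate on the Fourier coefficients of the correction terms. The last is the Poincar\'e sphere, and it cancels by Daemi's refinement \cite{Dae20} of an instanton argument of Taubes \cite{Tau87}.

Correction terms and Taubes' theorem were combined in \cite{CMM24} to study interiors of compact contractible smooth manifolds. For earlier uses of the Fourier transform of correction terms, see Miller Eismeier \cite{ME22}. The use of Elkies' theorem goes back to Ozsv\'ath and Szab\'o \cite{OS03}; see also Larson \cite{Lar18}.

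\subsection{Organisation}
Section \ref{sec:green} proves Theorem \ref{thm:D}. Section \ref{sec:cuts} introduces cuts and the constant $d_0$. Section \ref{sec:definite} constructs the definite fillings and proves Theorem \ref{thm:C}. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:final}.

\section{Green's functions and $\mu$-bubbles}\label{sec:green}

Let $(M,g)$ be as in Theorem \ref{thm:D}. Fix a smooth compactly supported $\rho\geq0$ with $\int\rho=1$, and put $u=G\rho$. Then $u$ is the increasing, locally uniform limit of the solutions $u_k$ of $Lu_k=\rho$ with zero boundary values on a smooth exhaustion. We extend $u_k$ by zero. The maximum principle shows that $u$ is bounded. The Harnack inequality gives $u\leq C\,G(o,\cdot)$ outside a compact set, so $u\in L^5$.

The first step is to find hypersurfaces of small area for the metric $u^2g$.

\begin{lemma}\label{lem:small}
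For every compact $K\subset M$ and every $\delta>0$, there is a compact smooth domain $\Omega_0\supset K$ with $\int_{\partial\Omega_0}u^3<\delta$.
\end{lemma}
\begin{proof}
Let $0<2t<\min_Ku$. Testing $Lu_k=\rho$ against $\min(u_k,2t)$ gives
\[
6\int_{\{u_k<2t\}}|\nabla u_k|^2\leq2t.
\]
By the coarea formula and the Cauchy--Schwarz inequality,
\[
\bigg(\frac1t\int_t^{2t}\int_{\{u_k=s\}}u^3\,ds\bigg)^2
=\bigg(\frac1t\int_{\{t<u_k<2t\}}u^3|\nabla u_k|\bigg)^2
\leq\frac1{3t}\int_{\{u_k<2t\}}u^6.
\]
Since $u^6$ is integrable, the limit superior of the right side as $k\to\infty$ is at most $\frac23\int_{\{u\leq2t\}}u^5$. This tends to zero with $t$. So we may take $\Omega_0=\{u_k\geq s\}$, with $t$ small, $k$ large, and $s\in(t,2t)$ a suitable regular value.
\end{proof}

We use a non-positive prescribing function as an outer barrier; cf.\ \cite{CL24,Che26}. Small area takes the place of the inner barrier.

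\begin{proof}[Proof of Theorem \ref{thm:D}]
Choose a partition of unity $\{\rho_i\}$ with compact supports, and $c_i>0$ so small that $v=1+\sum c_iG\rho_i$ converges smoothly on compact sets. Then $v\geq1$ and $Lv>0$. Hence
\[
g_\epsilon=(u+\epsilon v)^2g,\qquad 0<\epsilon\leq1,
\]
is complete and psc. On each compact set these metrics are uniformly equivalent.

We may assume that the given compact set $K$ has non-empty interior. Fix a connected compact smooth domain $K'$ with $K\subset\inte K'$. Given $\delta>0$, apply Lemma \ref{lem:small} to $K'$. Then choose $\epsilon$ so that $\partial\Omega_0$ has $g_\epsilon$-area less than $\delta$. From now on we work with $g_\epsilon$. The constants $C$ and $s_0$ below do not depend on $\delta$ or $\epsilon$.

Let $r\geq0$ be a smooth proper function with $|\nabla r|\leq1$ and $r=0$ on $\Omega_0$. Let $\chi\geq0$ be a non-zero smooth function supported in $(0,1)$, with $2\chi<\min_{\{r\leq1\}}\scal$. The solution of
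\[
\phi'=\phi^2/6+\chi,\qquad \phi(0)=0,
\]
blows up at a finite time $T$. After rescaling $\chi$ slightly, $T$ is a regular value of $r$. On $\{r<T\}$ the function $h=-\phi(r)$ is non-positive, vanishes on $\Omega_0$, and satisfies
\begin{equation}\label{eq:h}
\scal+\tfrac13h^2-2|\nabla h|\geq\scal-2\chi(r)>0.
\end{equation}
Minimise $\Per(\Omega)-\int_\Omega h$ among sets of finite perimeter with $K\subset\Omega\Subset\{r<T\}$. Since $h\to-\infty$ as $r\to T$, the level sets of $r$ near $T$ are barriers, and a minimiser $\Omega$ exists as in \cite[Proposition 12]{CL24}. Comparison with $\Omega_0$ gives $\Per(\Omega)<\delta$.

We claim that $\Omega$ contains a neighbourhood of $K$ when $\delta$ is small. Since $K\subset\Omega$, the relative isoperimetric inequality in $K'$ gives $\Vol(K'\setminus\Omega)\leq C\delta^{4/3}$. Fix a small $s_0>0$ with $B_{s_0}(x)\subset K'$ for all $x\in K$, and put $m(s)=\Vol(B_s(x)\setminus\Omega)$. As $h=0$ on $K'$, comparison with $\Omega\cup B_s(x)$ gives $\Per(B_s(x)\setminus\Omega)\leq2m'(s)$ for almost every $s<s_0$. Thus $m^{3/4}\leq Cm'$. If $m(s_0/2)>0$, integration gives $m(s_0)\geq(s_0/8C)^4$, which is false for small $\delta$. This proves the claim.

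The constraint $K\subset\Omega$ is therefore inactive. So $W=\overline\Omega$ has smooth boundary $\Sigma$ with $\mathrm H=h$. The second variation formula gives
\[
\int_\Sigma f\,\mathcal L_\Sigma f\geq\frac12\int_\Sigma\big(\scal+|\mathrm{II}|^2-2|\nabla h|\big)f^2
\]
for every smooth $f$. Since $|\mathrm{II}|^2\geq h^2/3$, the result follows from \eqref{eq:h}.
\end{proof}

Note that $\lambda_1(\mathcal L_\Sigma)>0$ implies $-8\Delta_\Sigma+\scal_\Sigma>0$. So the induced metric on $\Sigma$ is conformal to a psc metric.

\begin{remark}\label{rem:examples}
Condition \eqref{eq:G} holds whenever
\[
\|f\|_{L^q}^2\leq C\int|\nabla f|^2+\scal f^2\qquad\text{for all } f\in C_c^\infty(M),
\]
for some $q\in[2,4]$. Indeed, testing $Lu_k=\rho$ against $u_k$ then bounds $u_k$ in $L^q$. Thus $G$ exists and lies in $L^q\cap L^\infty$ at infinity. The case $q=2$ includes uniformly psc metrics, and $q=4$ includes ends bi-Lipschitz to a cone.

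If instead $\mathrm{Ric}\geq0$, the Li--Yau estimate \cite{LY86} and Minkowski's inequality give
\[
\|G(o,\cdot)\|_{L^5(M\setminus B_1(o))}\leq C\int_1^\infty t\,\Vol(B_t(o))^{-4/5}\,dt.
\]
This is finite if $\Vol(B_t(o))\geq ct^\alpha$ for large $t$, with $\alpha>5/2$.
\end{remark}

\begin{remark}\label{rem:sharp}
Let $\lambda(r)$ be smooth, equal to $1$ near $r=0$ and to $1/3$ for large $r$. On $\RR^2\times T^2$ take the metric $dr^2+a^2d\theta^2+b^2g_{T^2}$, with $a=r$ and $b=1$ near $r=0$, determined by
\[
\frac{a'}a=\lambda H,\qquad \frac{b'}b=\frac{1-\lambda}2H,\qquad
\Big(\frac1H\Big)'=\frac{1+\lambda^2}2+\frac{(1-\lambda)^2}4.
\]
It is complete and scalar-flat, and $a,b$ grow like $r^{1/2}$. So $G$ decays like $r^{-1/2}$ and lies in $L^q$ at infinity for every $q>5$. But the boundary of any large domain maps to $T^3$ with degree one, and hence admits no psc metric.
\end{remark}

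\section{Cuts and their correction terms}\label{sec:cuts}

\subsection{Notation and conventions}
We write $d(Y,\fs)$ for the correction term of a spin$^c$ rational homology sphere, and extend it additively to disjoint unions. It changes sign with the orientation. Let $Z$ be a smooth compact oriented four-manifold with $b^+(Z)=0$ whose boundary is a union of rational homology spheres. We call such a $Z$ \emph{negative definite}. By \cite[Theorem 9.6]{OS03}, every spin$^c$ structure $\ft$ on $Z$ satisfies
\begin{equation}\label{eq:OS}
c_1(\ft)^2+b_2(Z)\leq4\,d(\partial Z,\ft).
\end{equation}
Here $1$-handles and surgeries on circles reduce the statement to the case where $\partial Z$ is connected and $b_1(Z)=0$. Using both orientations, we see that $d(\partial Z,\ft)=0$ if $b_2(Z)=0$.

Spin and spin$^c$ structures make sense on topological manifolds, as trivialisations of $w_2$ and of its integral Bockstein. Every compact oriented topological four-manifold has a spin$^c$ structure. On a closed one, every characteristic vector of the intersection form is some $c_1(\ft)$ modulo torsion. Elkies' theorem \cite{Elk95} states that a negative definite unimodular lattice of rank $n$ has a characteristic vector $c$ with $c^2+n\geq0$, and has one with $c^2+n>0$ unless it is diagonalisable.

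Let $E_r$ denote $r$-surgery on the right-handed trefoil. Let $P=-E_1$ be the Poincar\'e sphere, which bounds the negative definite $E_8$ plumbing. We use three facts about spherical space forms.
\begin{enumerate}
\item[(S1)] Each one is a lens space (possibly $S^3$), a prism manifold, or $\pm E_{n/q}$ with $n\geq q\geq1$ coprime and $|n-6q|\in\{3,4,5\}$. This is Seifert's classification combined with \cite{Mos71}.
\item[(S2)] Each prism manifold is smoothly rational homology cobordant to a lens space, since its two fibres of order two form complementary legs \cite{Lec19}.
\item[(S3)] Each one other than $\pm E_1$, $\pm E_2$, $\pm E_3$, $\pm E_{7/2}$ bounds a negative definite manifold, with either orientation \cite[Proposition 4.5]{CP18}. The exceptions are denoted there by $I_1,O_1,T_1,I_7$.
\end{enumerate}

\subsection{Cuts}
In this section and the next, we fix a smoothing of $X\setminus S$ satisfying the hypothesis of Theorem \ref{thm:C}.

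\begin{definition}
A \emph{cut} is a compact smooth domain $W\subset X\setminus S$ such that $\Sigma=\partial W$ admits a psc metric, and $C=X\setminus\inte W$ lies in the interior of a handlebody neighbourhood $U$ of $S$.
\end{definition}

By Perelman's work, the prime summands of $\Sigma$ are spherical space forms and copies of $S^2\times S^1$. Attaching $3$-handles to $\Sigma\times[0,1]$ therefore gives a smooth cobordism $V$ from $\Sigma$ to a disjoint union $Y=\bigsqcup_aY_a$ of spherical space forms. Put
\[
\widehat W=W\cup V,\qquad \widehat C=(-V)\cup C,\qquad\text{so that}\quad \partial\widehat W=Y=-\partial\widehat C.
\]
The manifold $\widehat C$ is only topological. A spin$^c$ structure on $\Sigma$ with $c_1=0$ extends over $V$. In particular, the one coming from $U$ extends over $\widehat C$.

Given a cut $W$, choose a handlebody neighbourhood $U'\subset\inte C$ of $S$. After shrinking it, we may assume that $\partial U'$ is bicollared. Then choose a second cut $W'$ with $C'\subset\inte U'$; its associated objects carry a prime. The manifold
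\[
B=(-V)\cup(W'\setminus\inte W)\cup V'
\]
is a \emph{smooth} cobordism from $Y$ to $Y'$, and it contains $\widehat C\setminus\inte U'$.

\begin{lemma}\label{lem:constant}
We have $b_2(\widehat C)=b_2(B)=0$. There is a number $d_0$ such that $d(Y,\ft)=d_0$ for every spin$^c$ structure $\ft$ on $\widehat C$.
\end{lemma}
\begin{proof}
Each of $\widehat C$ and $B$ is obtained from a domain in $U$ by attaching $3$-handles. So its second homology comes from that domain, and its intersection form vanishes because $H_2(U)=0$. The rational form is also non-degenerate, because the boundary consists of rational homology spheres. Thus $b_2=0$.

Since $H^2(U';\ZZ)=0$, the restriction of $\ft$ to $\Sigma'$ is independent of $\ft$ and has $c_1=0$. Fix an extension of it over $V'$, with restriction $\fs'$ to $Y'$. Gluing gives a spin$^c$ structure on $B$, so $d(Y,\ft)=d(Y',\fs')$ by \eqref{eq:OS}.
\end{proof}

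\section{Definite fillings of cuts}\label{sec:definite}

The following is the main result of this section.

\begin{prop}\label{prop:definite}
For every cut, both $Y$ and $-Y$ bound negative definite manifolds.
\end{prop}

A pair $Y_a\sqcup-Y_a$ bounds $Y_a\times[0,1]$. By (S3), it is thus enough to show that $E_r$ and $-E_r$ occur equally often in $Y$ for $r=1,2,3,7/2$.

\subsection{The linking form}
The first case is an instance of a classical embedding obstruction; cf.\ \cite{KK80}.

\begin{lemma}\label{lem:two}
No component of $Y$ is $\pm E_2$.
\end{lemma}
\begin{proof}
Embed $U$ in $S^4$, so that $S^4=C\cup_\Sigma D$, and use $\ZZ/2$ coefficients. The function $x\mapsto\langle x^3,[\Sigma]\rangle$ on $H^1(\Sigma)$ is additive, because $x^2y+xy^2=\mathrm{Sq}^1(xy)=0$ on an oriented three-manifold. It vanishes on classes that extend over $C$ or over $D$. These classes span $H^1(\Sigma)$ by Mayer--Vietoris, so the function is zero. But a summand with first integral homology $\ZZ/2$ has linking form $\langle1/2\rangle$, and so it carries a class with $x^3=x\,\mathrm{Sq}^1x\neq0$.
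\end{proof}

\subsection{Fourier coefficients}
Let $\pm Y_a$ be $n/q$-surgery on the unknot or the right-handed trefoil, with $n\geq q\geq1$. Put $A(z)=1$ in the first case and $A(z)=z^2-z+1$ in the second. Write $H_a=H_1(Y_a;\ZZ)$, and identify $H^2(Y_a;\ZZ)$ with the characters of $H_a$. After fixing a spin$^c$ structure $\fs_a$, we can expand
\[
d(Y_a,\fs_a+\chi)=\sum_{y\in H_a}c_a(y)\chi(y).
\]
The numbers $|c_a(y)|$ depend neither on $\fs_a$ nor on the orientation. Let $\mu_n$ be the group of $n$-th roots of unity. The next formula is the known relation with Reidemeister torsion, and we include the computation.

\begin{lemma}\label{lem:fourier}
For a suitable isomorphism $H_a\cong\mu_n$ and all $z\neq1$,
\[
|c_a(z)|=\frac2n\cdot\frac{|A(z^q)|}{|1-z|\,|1-z^q|}.
\]
\end{lemma}
\begin{proof}
Use the standard affine labelling of spin$^c$ structures by $i\in\ZZ/n$, and let $f(i)$ be the correction terms of the surgery on the unknot. The recursion of \cite[Proposition 4.8]{OS03} gives
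\[
f(i+q)-f(i)=(2i+1-n)/n,\qquad 0\leq i<n.
\]
Multiplying by $z^i$ and summing, we find
\[
\sum_if(i)z^i=\frac{2z^q}{(z-1)(1-z^q)}.
\]
By \cite[Proposition 1.6]{NW15}, passing to the trefoil subtracts $2$ from $f(i)$ for $0\leq i<q$ and leaves the other values unchanged. This adds $2(1-z^q)/(z-1)$ to the sum, which replaces the numerator $2z^q$ by $2A(z^q)$.
\end{proof}

\begin{lemma}\label{lem:pairs}
For $r=3$ and $r=7/2$, the manifolds $E_r$ and $-E_r$ occur equally often in $Y$.
\end{lemma}
\begin{proof}
Attach the cobordisms of (S2) to the prism components of $\partial\widehat C$. This preserves $b_2(\widehat C)=0$ and, by \eqref{eq:OS}, the constancy in Lemma \ref{lem:constant}. For this proof we may therefore assume that Lemma \ref{lem:fourier} applies to every component. We regard lens spaces as surgeries on the unknot.

Let $H=\bigoplus H_a$, and let $N$ be the kernel of $H\to H_1(\widehat C;\ZZ)$. Since $b_2(\widehat C)=0$, the linking form $\lk$ vanishes on $N\times N$. Every character of $H/N$ extends to $H_1(\widehat C;\ZZ)$, and so its class in $H^2(Y;\ZZ)$ extends over $\widehat C$. Take the $\fs_a$ to be the restrictions of a spin$^c$ structure on $\widehat C$. Then $\sum_a\sum_yc_a(y)\chi(y)$ is the same for all characters $\chi$ of $H/N$. Hence
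\begin{equation}\label{eq:coset}
\sum_a\ \sum_{y\in H_a\cap(x+N)}c_a(y)=0\qquad\text{for every } x\in H\setminus N.
\end{equation}

Let $Y_a$ be $\pm E_3$ or $\pm E_{7/2}$. Then $H_a$ has order $p=3$ or $p=7$; let $y$ be a generator. As $\lk(y,y)\neq0$, we have $H_a\cap N=0$. As $c_a(y)\neq0$, equation \eqref{eq:coset} gives an index $b\neq a$ and an element $y'\in H_b$ with $y-y'\in N$. For $0<j<p$, the coset $jy+N$ meets no third summand $H_{b'}$. Indeed, an element $y''$ of that intersection would give
\[
0=\lk(y-y',jy-y'')=j\lk(y,y).
\]
In particular $b$ is unique, and we call it the \emph{partner} of $a$. We shall show that $Y_b=-Y_a$.

Let $n/q$ and $A$ be the data of $Y_b$. Put $K=H_b\cap N$ and $m=|K|$. We have $y'\notin K$ and $py'\in K$, so $K+\langle y'\rangle$ has order $pm$. This subgroup is orthogonal to $K$, because $\lk(k,y')=-\lk(k,y-y')=0$ for $k\in K$. Thus $n\geq pm^2$. Equation \eqref{eq:coset} now reads
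\begin{equation}\label{eq:partner}
c_a(jy)=-\sum_{z\in jy'+K}c_b(z),\qquad 0<j<p.
\end{equation}
Under $H_b\cong\mu_n$, the cosets on the right fill out $\Lambda=\mu_{pm}\setminus\mu_m$, which is permuted by $z\mapsto z^q$.

\emph{Suppose first that $Y_b$ is a lens space or that $m>1$.} The identity $\sum_{z\in\mu_k\setminus\{1\}}|1-z|^{-2}=(k^2-1)/12$ gives
\[
\sum_{z\in\Lambda}\frac1{|1-z|^2}=\frac{m^2(p^2-1)}{12}.
\]
For $|z|=1$ we also have
\[
\frac{|z^2-z+1|^2}{|1-z|^2}=\frac1{|1-z|^2}-z-\bar z,
\]
and $\sum_{z\in\Lambda}z=0$ if $m>1$. So in both cases $\sum_{\Lambda}|A(z)|^2|1-z|^{-2}$ also equals $m^2(p^2-1)/12$. By \eqref{eq:partner}, Lemma \ref{lem:fourier} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:bound}
\sum_{j=1}^{p-1}|c_a(jy)|\leq\frac2n\cdot\frac{m^2(p^2-1)}{12}\leq\frac{p^2-1}{6p}.
\end{equation}
For $p=3$, the left side is $8/9$ and the right side is $4/9$. For $p=7$, the values of
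\[
\frac{|z^4-z^2+1|}{|1-z|\,|1-z^2|}\qquad\text{at } z=e^{2\pi ik/7},\quad k=1,2,3,
\]
exceed $1.06$, $0.91$ and $0.14$ respectively. So the left side of \eqref{eq:bound} exceeds $\frac47\cdot2.11$, while the right side is $\frac47\cdot2$. In either case we have a contradiction.

\emph{Therefore $Y_b=\pm E_{n/q}$ is not a lens space, and $m=1$.} Take absolute values in \eqref{eq:partner} and multiply over $j$. This gives
\[
(2/p)^{p-1}\,\Pi=(2/n)^{p-1}\,\Pi,\qquad
\Pi=\prod_{z\in\mu_p\setminus\{1\}}\frac{|z^2-z+1|}{|1-z|^2}\neq0.
\]
So $n=p$. The condition $|n-6q|\in\{3,4,5\}$ then determines $q$, and $Y_b=\pm Y_a$. If $Y_b=Y_a$, write $y'=ky$ under this identification. Then
\[
0=\lk(y-y',y-y')=(1+k^2)\lk(y,y),
\]
which is impossible because $-1$ is not a square modulo $3$ or $7$. Hence $Y_b=-Y_a$. The partner of $b$ is $a$, so the components in question are matched in opposite pairs.
\end{proof}

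\subsection{Poincar\'e spheres}
Daemi associates to each integral homology sphere $Q$ a number $\Gamma_Q(1)\in(0,\infty]$. We use the following properties \cite[Theorems 3 and 6]{Dae20}.
\begin{enumerate}
\item[(D1)] Let $R$ be a connected smooth cobordism from $Q$ to $Q'$ with $b_1(R)=b^+(R)=0$. Then $\Gamma_{Q'}(1)\leq\Gamma_Q(1)-\eta$ for some $\eta\geq0$. Moreover $\eta>0$, unless some representation $\pi_1(R)\to SU(2)$ is non-trivial on both ends.
\item[(D2)] $\Gamma_{\#^\ell P}(1)=1/120$ for every $\ell\geq1$, and $\Gamma_{S^3}(1)=\infty$.
\end{enumerate}
We also recall that, up to sign, the two non-trivial flat $SU(2)$ connections on $P$ have Chern--Simons invariants $1/120$ and $49/120$ in $\RR/\ZZ$ \cite{FS90}.

\begin{lemma}\label{lem:poincare}
The manifolds $P$ and $-P$ occur equally often in $Y$.
\end{lemma}
\begin{proof}
Suppose not. After reversing the orientation of $X$ if necessary, $P$ occurs more often than $-P$. Lemmas \ref{lem:two} and \ref{lem:pairs} apply to both cuts $W$ and $W'$. Using (S3), products and $E_8$ plumbings, we can therefore write
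\[
Y=P\sqcup\partial Z,\qquad Y'=(P\sqcup\dots\sqcup P)\sqcup(-\partial Z'),
\]
with $Z$ and $Z'$ negative definite. The number of displayed copies of $P$ in $Y'$ may be zero. Then $R_0=Z\cup B\cup Z'$ is a smooth cobordism from $P$ to these copies, and $b^+(R_0)=0$.

We claim that every flat $SU(2)$ bundle on $R_0$ has trivial holonomy on the incoming $P$. Restrict the bundle to $Z\cup(\widehat C\setminus\inte U')$. On each component of $U'$, the inclusion of the boundary is an isomorphism on $\pi_1$. So the restriction extends to a flat bundle on $Z\cup\widehat C$, which is a compact oriented topological manifold with boundary $-P$. Thus $[P]$ maps to zero in $H_3(BSU(2)^\delta;\ZZ)$, where $SU(2)^\delta$ has the discrete topology. The Chern--Simons invariant is the value of the Cheeger--Simons class on this homology class, so it vanishes. This proves the claim.

Keep the component of $R_0$ that contains the incoming $P$. Join its outgoing boundary components by $1$-handles, or remove a ball if there are none. Then kill $b_1$ by surgery on interior circles. We obtain a cobordism $R$ from $P$ to $\#^\ell P$, for some $\ell\geq0$, with $b_1(R)=b^+(R)=0$. The map $\pi_1(P)\to\pi_1(R)$ factors through the fundamental group of the chosen component. So every representation $\pi_1(R)\to SU(2)$ is trivial on the incoming end. Now (D1) gives $\Gamma_{\#^\ell P}(1)<1/120$, contradicting (D2).
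\end{proof}

Lemmas \ref{lem:two}, \ref{lem:pairs} and \ref{lem:poincare} prove Proposition \ref{prop:definite}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
We must show that $d_0=0$. Let $Z$ be negative definite with $\partial Z=Y$. By Lemma \ref{lem:constant}, the closed topological manifold $Z\cup\widehat C$ has the same rational intersection form as $Z$. Elkies' theorem gives a spin$^c$ structure $\ft$ on it with $c_1(\ft)^2+b_2(Z)\geq0$. Applying \eqref{eq:OS} to the smooth piece $Z$, we get $d_0=d(Y,\ft)\geq0$. The same argument with the opposite orientation gives $d_0\leq0$.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:final}

Suppose that $S$ is thin and that a smoothing of $X\setminus S$ has a complete metric with $\scal\geq0$ satisfying \eqref{eq:G}. The manifold $X\setminus S$ is connected, since each handlebody has connected boundary. By Theorem \ref{thm:D}, the hypothesis of Theorem \ref{thm:C} holds. Moreover, there is a cut $W$ with a psc metric for which $\lambda_1(\mathcal L_\Sigma)>0$. We fix this cut.

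For a spin three-manifold $\Sigma$ with a psc metric, Kumar and Zhang \cite[\S4]{KZ26} consider
\[
\nu(\Sigma)=\indaps(Z)+\tfrac18\sigma(Z),
\]
where $Z$ is any smooth spin filling, with any metric extending the given one. This is independent of $Z$ by the index theorem. It is independent of the psc metric because the space of such metrics is path connected \cite{BK19}. One may also use a boundary metric that is only conformal to a psc metric, since the Dirac operator stays invertible under conformal changes.

\begin{lemma}\label{lem:nu}
For every spin structure on $\Sigma$ that comes from $U$, we have $\nu(\Sigma)=0$.
\end{lemma}
\begin{proof}
The spin structure extends over $V$. Read from $Y$, the cobordism $V$ consists of $1$-handles. So $\sigma(V)=0$, and $V$ has a psc metric that is a product near its ends, by the Gromov--Lawson construction. Its APS index therefore vanishes, and $\nu(\Sigma)=\sum_a\nu(Y_a)$, as in \cite[\S4.1]{KZ26}. For a spin spherical space form, Ue \cite{Ue09} identified the index defect with the correction term; in our normalisation, $d=-2\nu$. The sum thus vanishes by Theorem \ref{thm:C}.
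\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Remark \ref{rem:examples}, it is enough to prove the second statement. Suppose that such a metric exists, and give the cut $W$ the spin structure of $X$. By \cite[Theorem B]{KZ26}, a compact spin four-manifold with $\scal>0$ and $\lambda_1(\mathcal L_{\partial W})>0$ has $\indaps(W)=0$. Lemma \ref{lem:nu} then gives $\sigma(W)=0$. Also $\sigma(C)=0$, because $C\subset U$. So $\sigma(X)=0$ by Novikov additivity, which is a contradiction.
\end{proof}

There are two further obstructions. They need no assumption on $w_2(X)$ or $\pi_1(X)$.

\begin{prop}\label{prop:further}
Under the assumptions of this section, the Kirby--Siebenmann invariant $\ks(X)$ vanishes. If the intersection form of $X$ is definite, then it is diagonalisable.
\end{prop}
\begin{proof}
Give $C$ a spin structure from $U$, and let $Z$ be a smooth spin filling of $\Sigma$. The index $\indaps(Z)$ is even, because the Dirac operator and the APS boundary condition are quaternionic linear. So $\sigma(Z)\equiv0\pmod{16}$ by Lemma \ref{lem:nu}. The invariant $\ks$ is additive under gluing along the boundary, vanishes on smooth manifolds, and equals $\sigma/8$ modulo $2$ on closed spin manifolds \cite[\S10.2]{FQ90}. Hence
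\[
\ks(X)=\ks(C)=\ks(Z\cup C)\equiv\sigma(Z)/8\equiv0\pmod2.
\]

Now suppose that the form of $X$ is definite, and orient $X$ so that it is negative. Any spin$^c$ structure $\ft$ on $X$ has $c_1=0$ on $U$, so $\ft|_W$ extends over $\widehat W$. Since $H_2(U,\partial U)=0$, the group $H_2(W;\QQ)$ maps onto $H_2(X;\QQ)$. It also maps onto $H_2(\widehat W;\QQ)$. Both targets have non-degenerate forms, so both are the quotient of $H_2(W;\QQ)$ by its radical. Thus $X$ and $\widehat W$ have the same rational form and the same value of $c_1(\ft)^2$. By \eqref{eq:OS} and Theorem \ref{thm:C},
\[
c_1(\ft)^2+b_2(X)\leq4\,d(Y,\ft)=0.
\]
This holds for every $\ft$, so the form is diagonalisable by Elkies' theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Remark \ref{rem:examples} shows that (1) implies (2).

Assume (2). If the intersection form of $X$ is even, then $X$ is spin, and $\sigma(X)=0$ by Theorem \ref{thm:A}. The form is then a sum of hyperbolic planes. If the form is odd and indefinite, it is diagonalisable by the classification of indefinite unimodular forms. If it is odd and definite, it is diagonalisable by Proposition \ref{prop:further}. In all cases $\ks(X)=0$. By Freedman's classification \cite[\S10.1]{FQ90}, the form and $\ks$ determine $X$ up to homeomorphism, and (3) follows.

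Finally, the manifolds in (3) have psc metrics in their standard smooth structures. The construction of \cite{GL80} replaces a small ball around each point of $S$ by a round half-cylinder, keeping the scalar curvature positive. This gives (1).
\end{proof}

\end{document}
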